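\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\Z}{\mathcal Z}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\Exc}{\operatorname{Exc}}
\renewcommand{\div}{\operatorname{div}}

\begin{document}

\title[Isoperimetric sets in contact three-manifolds]{Regularity of isoperimetric sets in contact sub-Riemannian three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the boundary of an isoperimetric set in any contact sub-Riemannian three-manifold is a locally flat topological surface. It is an intrinsic Lipschitz graph outside a closed set of dimension at most one. Both results hold for almost minimizers of the perimeter with an error of H\"older type, and in this class the dimension bound is sharp. In a closed manifold, isoperimetric sets of small volume are topological balls.
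\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the regularity of isoperimetric sets in three-dimensional contact sub-Riemannian manifolds, whose local model is the Heisenberg group $H^1$. Franceschi, Montefalcone and Monti \cite{FMM} followed a family of CMC spheres from the Riemannian Heisenberg group to its sub-Riemannian limit. They conjectured that these spheres are isoperimetric, and reduced the conjecture to a question on the topology of isoperimetric sets. Their conjecture was recently proved in \cite{EM}, and Pansu's conjecture in \cite{CKL}. In a general contact manifold there is no explicit candidate to compare with. Isoperimetric sets exist when the manifold is closed, see \cite{GR}, and the first question is whether their boundaries are surfaces at all. We show that they are. The proof starts from the second variation of area along the limit considered in \cite{FMM}.

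We identify $H^1$ with $\R^2\times\R$, with points $(z,t)$, $z=(x,y)$, and with the product $(z,t)(z',t')=(z+z',t+t'+\frac12(xy'-yx'))$. The vector fields
\[
X=\partial_x-\frac y2\,\partial_t,\qquad Y=\partial_y+\frac x2\,\partial_t,\qquad T=\partial_t=[X,Y]
\]
are left-invariant. We write $\nabla_H=(X,Y)$, $\pi(z,t)=z$ and $\delta_r(z,t)=(rz,r^2t)$. The balls $B_r(p)$, $B_r=B_r(0)$, and Hausdorff dimension refer to the Carnot--Carath\'eodory distance, for which smooth surfaces have dimension three.

A set $E$ has locally finite perimeter if $\nabla_H1_E=-\nu_E\mu_E$ for a Radon measure $\mu_E$ and a unit vector $\nu_E=(\nu_1,\nu_2)$. The reduced boundary $\partial^*E$ consists of the points where the averages of $\nu_E$ on small balls converge to a unit vector. For an invertible $2\times2$ matrix $A$, let
\[
P(E;U)=\mu_E(U),\qquad P_A(E;U)=\int_U|A\nu_E|\,d\mu_E .
\]
We fix $\Lambda\ge1$, only consider matrices with $|A|,|A^{-1}|\le\Lambda$, and define the deficit of $E$ in a ball $B$ as
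\[
D(E;B)=\min_A\ \sup\big\{P_A(E;B)-P_A(F;B):E\Delta F\Subset B\big\}.
\]
The set $E$ is an \emph{almost minimizer} in an open set $\Omega$ if
\begin{equation}\label{almost}
D(E;B_r(p))\le\omega(r)\,r^3\qquad\text{for all }B_r(p)\Subset\Omega,
\end{equation}
where $\omega(r)\to0$ as $r\to0$. In Section \ref{S2}, we check that an isoperimetric set in a contact manifold satisfies \eqref{almost} in Darboux coordinates, with $\omega(r)=Cr$ for small $r$.

In the Euclidean space, almost minimizers with $\omega(r)=Cr^\beta$ have a H\"older continuous normal off a small closed set \cite{T}. In $H^1$ the linearized equation is not even hypoelliptic, and there are many nonsmooth minimizers, see \cite{Pa,CHY1,R,NR}. The regularity results of \cite{CCM,CHY2} concern surfaces that are assumed to be Euclidean Lipschitz or $C^1$. For general minimizers there is a Lipschitz approximation \cite{Mo}, while the height estimate of \cite{MV2} is limited to higher dimensions.

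In Section \ref{S3}, we approximate a set minimizing a prescribed mean curvature functional by stable Riemannian surfaces, using a penalization borrowed from \cite{CKL}. We test their stability with truncations of a localized vertical translation. The idea of comparing a set with its localized translates comes from \cite{SV,CSV}, and variations along contact flows were studied in \cite{NG}. In Theorem \ref{short}, we show that the boundary points that do not lie on a characteristic arc of length $s$ have measure $O(s^4)$. The exponent is larger than the dimension of the boundary. This gain takes the place of the decay of the excess in the Euclidean theory.

In Section \ref{S4}, we describe the possible blow-ups. By Theorem \ref{entire}, an entire minimizer is a vertical half-space or is bounded by a $t$-graph built on a convex solution of the eikonal equation. Entire minimizers were classified in \cite{HRR} among $C^2$ surfaces, and in \cite{NSC,Y} among Euclidean Lipschitz or ruled intrinsic graphs. For higher dimensions, see \cite{GV}.

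Our main results are in the last two sections. In Section \ref{S5}, we assume \eqref{almost} with $\omega(r)=Cr^\beta$. In Theorem \ref{main}, we prove that $\partial E$ is an intrinsic Lipschitz graph near every point of $\partial^*E$, that $\nu_E$ is continuous on $\partial^*E$, and that
\[
\dim(\partial E\setminus\partial^*E)\le1 .
\]
The bound is sharp, and $\partial E\setminus\partial^*E$ may be dense in an open part of $\partial E$, see Remark \ref{sharp}.

In Section \ref{S6}, we deal with all points, singular or not. In Theorem \ref{surface}, we prove that the boundary of any almost minimizer is a locally flat topological surface. Using \cite{CKL}, we deduce in Theorem \ref{small} that isoperimetric sets of small volume in a closed contact manifold are topological balls. We do not determine the genus for large volumes, and we do not prove that blow-ups are unique at singular points.

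\section{Isoperimetric sets are almost minimizers}\label{S2}

We use the compactness theorem and the coarea formula for functions of bounded horizontal variation, the Sobolev inequality $\|v\|_{4/3}\le C|\nabla_Hv|(H^1)$, and the relative isoperimetric inequality in balls, see \cite{GN}. We also use that a set with constant normal in all of $H^1$ is a vertical half-space, see \cite{FSSC1}. Unless stated otherwise, $c,C>0$ depend only on $\Lambda$.

The automorphism $(z,t)\mapsto(Lz,t\det L)$, with $L$ the inverse transpose of $A$, transforms $P_A$ into a multiple of $P$. Let $A$ realize $D(E;B)$ and let $0\le\zeta\le1$ be a cutoff function in $B$. The coarea formula for $\zeta1_F+(1-\zeta)1_E$ gives, for any set $F$,
\begin{equation}\label{cut}
\int\zeta|A\nu_E|\,d\mu_E\le\int\zeta|A\nu_F|\,d\mu_F+\Lambda\int_{E\Delta F}|\nabla_H\zeta|+D(E;B).
\end{equation}
For $\eta>0$, we say that $E$ is \emph{$\eta$-minimal} in $U$ if $D(E;B_s(q))\le\eta s^3$ for all $B_s(q)\Subset U$.

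\begin{lemma}\label{density}
There are $\eta_0,c_0>0$ such that, if $E$ is $\eta_0$-minimal in $B_{2r}(p)$ and $p\in\spt\mu_E$, then
\[
\min\{|E\cap B_r(p)|,|B_r(p)\setminus E|\}\ge c_0r^4,\qquad c_0r^3\le\mu_E(B_r(p))\le Cr^3 .
\]
\end{lemma}

\begin{proof}
The upper bound is \eqref{cut} with $F=\emptyset$. Let $\theta(q,s)=s^{-4}|E\cap B_s(q)|$. The same inequality and the Sobolev inequality for $\zeta1_E$ give
\[
\theta(q,s/2)\le C(\theta(q,s)+\eta_0)^{4/3}.
\]
For small $\eta_0$, the bound $\theta(q,s)\le\eta_0$ therefore passes from $s$ to $s/2$. If $\theta(p,r)\le\eta_0/16$, then $E$ has no density point in $B_{r/2}(p)$, against $p\in\spt\mu_E$. The complement is treated in the same way. The remaining bound follows from the relative isoperimetric inequality.
\end{proof}

From now on, such sets are normalized so that they are open and $\partial E=\spt\mu_E$. The boundary is then Lebesgue negligible.

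\begin{lemma}\label{compact}
Let $E_j$ be $\eta_0$-minimal in a ball $B$, with $D(E_j;B)\to0$. A subsequence converges in $L^1_{\rm loc}(B)$ to a set $E$ that minimizes some $P_A$ in $B$. The boundaries converge locally in the Hausdorff sense, and
\[
\int\varphi(p,\nu_{E_j})\,d\mu_{E_j}\to\int\varphi(p,\nu_E)\,d\mu_E\qquad\text{for all }\varphi\in C_c(B\times S^1).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{density}, we may assume that the sets, their boundaries and the matrices converge. Inequality \eqref{cut} for $E_j$ and lower semicontinuity show that $E$ is a minimizer. With $F=E$, they show that the measures $P_A(E_j;\cdot)$ converge to $P_A(E;\cdot)$. The last claim is Reshetnyak's continuity theorem.
\end{proof}

We call \emph{model} a set with nonempty boundary that minimizes some $P_A$ in all of $H^1$. Let $E_{p,r}=\delta_{1/r}(p^{-1}E)$. If $E$ is an almost minimizer, the points $p_j\in\partial E$ stay in a compact subset of $\Omega$, and $r_j\to0$, then a subsequence of $E_{p_j,r_j}$ converges to a model.

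Now let $M$ be a three-manifold with a contact distribution, a smooth metric on this distribution, and a smooth volume. We denote its perimeter by $P_M$. We call a set \emph{isoperimetric} if it minimizes $P_M$ under compactly supported perturbations that preserve the volume.

\begin{proposition}\label{iso}
Let $E\subset M$ be isoperimetric. In a Darboux chart around any point, $E$ satisfies \eqref{almost} for some $\Lambda$, with $\omega(r)=C_Er$ for small $r$.
\end{proposition}

\begin{proof}
In the chart, $P_M(E;U)=\int_U|A(p)\nu_E|\,d\mu_E$ with $A(p)$ smooth. Fix a point $p_0$ in the support of the perimeter. Suppose that, away from $p_0$, we can change the volume of $E$ by any small amount $\pm v$, while the perimeter increases by at most $\kappa(v)\le v^{3/4}$, with $\kappa$ nondecreasing. For $p$ near $p_0$, comparison with $E\setminus B_r(p)$ gives $\mu_E(B_r(p))\le Cr^3$. Freezing $A$ at $p$, we obtain
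\[
D(E;B_r(p))\le Cr^4+\kappa(Cr^4).
\]

A smooth solid torus of revolution about the $t$-axis has no characteristic points. Let $G$ be a left translate of its dilate by $s$, placed in a chart around a second point of the support. Its horizontal normal extends to a horizontal field $V$ with $|V|\le1$ and $|\div V|\le C/s$. We have $P_M(G)=\int_G\div V$ and $P_M(E\cap G)\ge\int_{E\cap G}\div V$. By submodularity, replacing $E$ with $E\cup G$ increases the perimeter by at most $C|G\setminus E|/s$.

Take a continuous path of such tori $G_s$, $0<s\le s_1$, that shrinks to a density point of $E$ as $s\to0$ and satisfies $|G_{s_1}\setminus E|>0$. Then $|G_s\setminus E|=o(s^4)$. Hence every small $v$ is added by some $G_s$ with $v^{1/4}=o(s)$. We argue in the same way for the complement, and find $\kappa(v)=o(v^{3/4})$.

Thus Lemma \ref{density} applies near every boundary point, and both $E$ and its complement have interior points there. The paths can now start from a fixed torus inside $E$, or inside its complement. This gives $\kappa(v)\le C_Ev$.
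\end{proof}

\section{Second variation in the sub-Riemannian limit}\label{S3}

For $0<\e\le1$, consider the Riemannian metric for which $E_1=X$, $E_2=Y$, $E_3=\e T$ is an oriented orthonormal frame. Let $P_\e(F;\cdot)$ be the total variation of $(X,Y,\e T)1_F$. If $\Sigma=\partial F$ is smooth, this measure is $\e$ times the Riemannian area, and we denote it by $\mu$. Let $N=\sum N_iE_i$ be the outer normal, $S$ the shape operator, and $h=\operatorname{tr}S$. We set
\[
\alpha=\la N,T\ra=N_3/\e,\qquad Z=N_2X-N_1Y,\qquad K(V)=\sum_i(VN_i)E_i .
\]
The field $Z$ is tangent to $\Sigma$, $|Z|^2=1-N_3^2$, and $K$ is an endomorphism of $T\Sigma$. Let $K^\circ=K-h\,Z\otimes Z$. In this section, $\nabla$ and $\div$ are the operators of $\Sigma$.

\begin{lemma}\label{identities}
We have $\div Z=\alpha$ and
\begin{equation}\label{q}
q:=|S|^2+\mathrm{Ric}(N)=|K|^2+2Z\alpha+\alpha^2|Z|^2 .
\end{equation}
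At points where $N_3^2\le1/2$, we also have
\begin{equation}\label{K0}
|K^\circ|\le C\e\big(|\nabla\alpha|+\alpha^2+|h\alpha|\big).
\end{equation}
\end{lemma}

\begin{proof}
For a test function $\varphi$, we have
\begin{equation}\label{divZ}
\int Z\varphi\,d\mu=\int_F(YX-XY)\varphi=-\int_FT\varphi=-\int\alpha\varphi\,d\mu .
\end{equation}
Let $\tau=1/(2\e)$. The covariant derivative of a left-invariant field $W$ in the direction $V$ is $\tau(V-2V_3E_3)\times W$, and $\mathrm{Ric}(N)=-2\tau^2(1-2N_3^2)$. Hence $S=K+J$, where $J(V)=\tau V\times N+2\tau V_3Z$.

Choose an orthonormal basis $e_1$, $e_2=N\times e_1$ with $E_3^\top=|Z|e_1$ and $Z=|Z|e_2$. Then $Je_1=\tau(1-2N_3^2)e_2$ and $Je_2=\tau e_1$, so that $\operatorname{tr}J^2=-\mathrm{Ric}(N)$. Let $a=\la Ke_1,e_1\ra$ and $b=\la Ke_2,e_1\ra$. Since $S$ is symmetric with trace $h$,
\[
\la Ke_1,e_2\ra=b+\alpha N_3,\qquad\la Ke_2,e_2\ra=h-a .
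\]
Moreover, $\e\nabla\alpha=\nabla N_3=|Z|(ae_1+be_2)$. This gives \eqref{K0} and
\[
\operatorname{tr}K^2=|K|^2-\alpha^2N_3^2,\qquad\operatorname{tr}(KJ)=Z\alpha+\alpha^2/2 .
\]
Expanding $|S|^2=\operatorname{tr}(K+J)^2$, we get \eqref{q}.
\end{proof}

In the rest of the section, $h$ is a smooth function with $\|h\|_{C^2(B_9)}\le1$, and $E$ minimizes $P(F;B_9)-\int_{F\cap B_9}h$ under compact perturbations. We denote by $\tilde\mu$ the image of $\mu_E$ under $p\mapsto(p,\nu_E(p))$.

\begin{lemma}\label{approx}
There are $\e_j\to0$, functions $h_j\to h$ in $C^2$, and sets $F_j\to E$ in $L^1(B_7)$ with the following properties. The surface $\Sigma_j=\partial F_j\cap B_7$ is a smooth stable critical point of $P_{\e_j}(F)-\int_Fh_j$, and
\begin{equation}\label{resh}
\int\varphi(p,N_1,N_2)\,d\mu_j\to\int\varphi\,d\tilde\mu\qquad\text{for all }\varphi\in C_c(B_7\times\R^2).
\end{equation}
\end{lemma}

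\begin{proof}
Let $U=B_r$, with $7<r<8$ and $\mu_E(\partial U)=0$. We mollify $1_E$, choose $\e_j$ small in terms of the mollification, and use the coarea formula. This gives sets $G_j\to E$ with $\limsup P_{\e_j}(G_j;U)\le P(E;U)$.

Fix a smooth function $g$ that is positive in $E\cap B_7$ and negative in $B_7\setminus\overline E$. For $\eta>0$, let $F_j$ minimize
\[
P_{\e_j}(F;U)-\int_{F\cap B_7}(h+\eta g)
\]
among the sets that agree with $G_j$ outside $B_7$. In dimension three, such minimizers are smooth in $B_7$. Let $F$ be a limit point of $F_j$. By lower semicontinuity and the minimality of $E$, we have $\int_{F\cap B_7}g\ge\int_{E\cap B_7}g$, and thus $F=E$. It follows that $P_{\e_j}(F_j;U)\to P(E;U)$. Now we let $\eta=\eta_j\to0$ slowly enough. Reshetnyak's theorem gives \eqref{resh}.
\end{proof}

Stability means that, for all Lipschitz functions $u$ with compact support,
\[
Q_j(u)=\int\big\{|\nabla u|^2-(q+Nh_j)u^2\big\}\,d\mu_j\ge0 .
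\]
Fix $\phi\in C_c^\infty(B_6)$ with $\phi=1$ in $B_5$. The flow $\Theta_s$ of the field
\[
V=(Y\phi)X-(X\phi)Y+\phi T
\]
preserves the horizontal distribution. Its differential is therefore block triangular in the frame $E_1,E_2,E_3$, and the only entries that depend on $\e$ are proportional to $\e$. Hence the area Jacobian of $\Theta_s$ has a second derivative in $s$ that is bounded independently of $\e$. For $w=\la V,N\ra$, which equals $\alpha$ in $B_5$, we obtain for large $j$
\begin{equation}\label{Qw}
Q_j(w)\le C .
\end{equation}

On $H^1\times\R^2$, with points $(p,n)$, we define the vector field
\[
\Z=n_2X-n_1Y+h(p)\big(n_2\partial_{n_1}-n_1\partial_{n_2}\big),
\]
and we call $\Phi_s$ its flow. When $|n|=1$, the orbits project to horizontal curves with unit speed and curvature $h$. For a function $\chi(p,n)$, we write $\hat\chi=\chi(p,N_1,N_2)$ on $\Sigma_j$.

\begin{proposition}\label{estimates}
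\emph{(i)} If $\zeta\ge0$ is Lipschitz, with compact support in $\Sigma_j\cap B_5$, then
\begin{equation}\label{BE}
\int_{\{|\alpha|<\zeta\}}|\nabla\alpha|^2d\mu_j\le2Q_j(w)+\int_{\{|\alpha|<\zeta\}}\big(2|\nabla\zeta|^2+4\zeta^4+2|Nh_j|\zeta^2\big)d\mu_j .
\end{equation}

\emph{(ii)} For large $j$, we have $\int_{B_3}(|\alpha|+|K|^2)\,d\mu_j\le C$.

\emph{(iii)} For $\chi\in C^\infty_c(B_3\times\R^2)$ and $\lambda>0$, we have
\[
\int|Z\hat\chi-\widehat{\Z\chi}|\,d\mu_j\to0,\qquad\limsup_j\int_{\{|\alpha|<\lambda\}}|\nabla\hat\chi|^2d\mu_j\le\int(\Z\chi)^2d\tilde\mu .
\]
\end{proposition}

\begin{proof}
(i) Testing the stability with $u=\max\{|w|,\zeta\}$, we find
\[
0\le Q_j(w)+\int_{\{|\alpha|<\zeta\}}\big\{|\nabla\zeta|^2-|\nabla\alpha|^2-(q+Nh_j)(\zeta^2-\alpha^2)\big\}\,d\mu_j .
\]
By \eqref{q}, on this set $-q(\zeta^2-\alpha^2)\le2|\nabla\alpha|\zeta^2\le\frac12|\nabla\alpha|^2+2\zeta^4$.

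(ii) Let $\zeta\in C_c^\infty(B_5)$, with $0\le\zeta\le1$ and $\zeta=1$ in $B_4$. We test with $u=\sqrt{w^2+\zeta^2}$. Where $\zeta>0$, let $G=\zeta\nabla\alpha-\alpha\nabla\zeta$. Then $|\nabla u|^2=|\nabla w|^2+|\nabla\zeta|^2-|G|^2/u^2$, and by \eqref{q}
\[
\frac{|G|^2}{u^2}+q\zeta^2=\frac{|G+u^2\zeta Z|^2}{u^2}+|K|^2\zeta^2+2\alpha\zeta Z\zeta-\zeta^4|Z|^2 .
\]
By stability and \eqref{Qw}, the integral of the left-hand side is at most $C$. By \eqref{divZ},
\[
\Big|\int\alpha\zeta Z\zeta\,d\mu_j\Big|=\Big|\int Z(\zeta Z\zeta)\,d\mu_j\Big|\le C+C\int\zeta|K|\,d\mu_j .
\]
We absorb the last term and obtain
\begin{equation}\label{square}
\int_{B_4}\Big\{\frac{|\nabla\alpha+(1+\alpha^2)Z|^2}{1+\alpha^2}+|K|^2\Big\}\,d\mu_j\le C .
\end{equation}
Next, let $\beta$ be the truncation of $\alpha$ to $[-1,1]$, and let $\zeta$ be a cutoff between $B_3$ and $B_4$. Then $\int\zeta\alpha\beta\,d\mu_j=-\int Z(\zeta\beta)\,d\mu_j\le C$ by \eqref{square}. This bounds the integral of $|\alpha|$.

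(iii) By \eqref{K0} and \eqref{square}, the integral of $|K^\circ|^2$ on $B_3\cap\{|\alpha|<\lambda\}$ tends to zero. By (ii), the integral of $|K^\circ|$ on $B_3\cap\{|\alpha|\ge\lambda\}$ is at most $C\lambda^{-1/2}$. Hence $\int_{B_3}|K^\circ|\,d\mu_j\to0$. The claims now follow from \eqref{resh} and from the pointwise bounds
\[
|Z\hat\chi-\widehat{\Z\chi}|\le C_\chi(|K^\circ|+|h_j-h|),\qquad|e_1\hat\chi|\le C_\chi(|K^\circ|+|N_3|+\e_j).\qedhere
\]
\end{proof}

We say that $(p,n)\in\partial E\times S^1$ is \emph{$s$-short} if its orbit leaves $\partial E\times S^1$ both at some time in $(0,s]$ and at some time in $[-s,0)$. This is a relatively open condition.

\begin{theorem}\label{short}
For $0<s\le1/4$, the points $p\in\partial^*E\cap B_1$ such that $(p,\nu_E(p))$ is $s$-short form a set of $\mu_E$-measure at most $Cs^4$.
\end{theorem}

\begin{proof}
Let $\mathcal K$ be a compact set of $s$-short pairs with $p\in B_1$. We cover it by finitely many flow boxes of $\Z$ in $B_2\times\R^2$, whose two ends lie off $\partial E\times\R^2$, and whose time coordinates satisfy $|\sigma_i|\le2s$. In each box we take a smooth function $\chi_i\ge0$ with compact support, which depends on time only near the ends. We arrange that $\chi_0=\sum\chi_i\ge1$ on $\mathcal K$.

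Let $\psi:[0,\infty)\to[0,1]$ be smooth, equal to the identity near $0$ and to $1$ on $[1,\infty)$. We set
\[
\chi=\psi(\chi_0),\qquad\sigma=\frac{\psi(\chi_0)}{\chi_0}\sum_i\chi_i\sigma_i .
\]
Then $|\sigma|\le2s$, and on $\partial E\times\R^2$ we have $\Z\chi=0$ and $\Z\sigma=\chi$. Let $m=\int\chi^4d\tilde\mu\ge\tilde\mu(\mathcal K)$. By Proposition \ref{estimates}(iii) and \eqref{divZ},
\begin{equation}\label{lower}
m=\lim_j\int Z(\hat\chi^3\hat\sigma)\,d\mu_j\le2s\liminf_j\int|\alpha|\hat\chi^3d\mu_j .
\end{equation}

Let $\zeta=\lambda\hat\chi$ with $\lambda=1/(16s)$, and let $\beta$ be the truncation of $\alpha$ to $[-\zeta,\zeta]$. Then $\zeta|\alpha|\le\alpha\beta+\zeta^2$, and
\[
\int\alpha\beta\hat\chi^2d\mu_j=-\int Z(\beta\hat\chi^2)\,d\mu_j\le\int_{\{|\alpha|<\zeta\}}|\nabla\alpha|\hat\chi^2d\mu_j+o(1).
\]
In \eqref{BE}, the term with $\nabla\zeta$ tends to zero, so the right-hand side is at most $C+9\lambda^4m+o(1)$. By \eqref{lower} and the Cauchy--Schwarz inequality,
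\[
8\lambda^2m=\frac{\lambda m}{2s}\le\lambda^2m+\sqrt{m(C+9\lambda^4m)}\le4\lambda^2m+\sqrt{Cm}.
\]
Therefore $m\le C\lambda^{-4}$.
\end{proof}

\section{Entire minimizers are half-spaces or $t$-graphs}\label{S4}

Let $\Psi:\R^2\to\R$ be convex, with two distinct unit subgradients $Z',Z''$ at points $z',z''$. If $Z\in\partial\Psi(z)$ is a unit vector, $s\ge0$ and $\bar z=z+sZ$, the monotonicity of $\partial\Psi$ gives $s|Z-Z'|\le2|\bar z-z'|$. The same holds for $Z''$, and so
\begin{equation}\label{back}
s\,|Z'-Z''|\le2|\bar z-z'|+2|\bar z-z''| .
\end{equation}
Moreover, the map $z\mapsto z+s\nabla\Psi(z)$ does not decrease distances. Thus, if $\Psi$ is not affine and $|\nabla\Psi|=1$ a.e., the formula
\begin{equation}\label{W}
\int\varphi\,W_\Psi\,dz=\int_0^\infty\!\!\int\varphi(z+s\nabla\Psi(z))\,dz\,ds
\end{equation}
defines a locally bounded function $W_\Psi\ge0$.

\begin{theorem}\label{entire}
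A set $E$ with nonempty boundary minimizes $P$ in $H^1$ if and only if one of the following holds.
\begin{itemize}
\item[(i)] $E$ is a vertical half-space.
\item[(ii)] $E$ or its complement is, up to a null set, $\{t<u(z)\}$, where $u:\R^2\to\R$ is locally Lipschitz and
\begin{equation}\label{u}
\Big(\frac x2-u_y,\ \frac y2+u_x\Big)=W_\Psi\nabla\Psi
\end{equation}
for a convex nonaffine function $\Psi$ with $|\nabla\Psi|=1$ a.e.
\end{itemize}
The normal of the subgraph in \emph{(ii)} satisfies $(\nu_2,-\nu_1)=\nabla\Psi$.
\end{theorem}

For instance, $\Psi=|z|$ gives the plane $t=0$, and $\Psi=|y|$ gives the saddle $t=xy/2$.

The proof needs two lemmas, in which $E$ minimizes $P$ in $H^1$. Here $h=0$, we write $Z=(n_2,-n_1)$, and $\Phi_s(p,n)=(p\cdot(sZ,0),n)$.

\begin{lemma}\label{split}
We have $\tilde\mu=\mu_++\mu_0+\mu_-$ for nonnegative measures that satisfy $\Z\mu_+\ge0$, $\Z\mu_0=0$ and $\Z\mu_-\le0$ as distributions. Moreover, $\mu_\pm\ll|\Z\mu_\pm|$.
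\end{lemma}

\begin{proof}
We apply Lemma \ref{approx} and \eqref{Qw} to $\delta_{1/R}E$ and scale back. This gives a function $w$ that equals $\alpha$ in $B_{5R}$ and satisfies $Q_j(w)\le C/R$. A diagonal argument, with $R\to\infty$, yields surfaces $\Sigma_j$ that have the properties in Lemma \ref{approx} on every ball, with $h_j\to0$. It also yields functions $w_j$, equal to $\alpha$ on larger and larger balls, with $Q_j(w_j)\to0$. Proposition \ref{estimates} holds on every ball, with constants depending on the ball. For $0<\delta<1$, inequality \eqref{BE} with $w_j$, and with $\zeta$ equal to $3\delta$ times a cutoff, gives
\begin{equation}\label{layer}
\limsup_j\int_{B_r\cap\{|\alpha|\le2\delta\}}|\nabla\alpha|^2d\mu_j\le C_r\delta^2 .
\end{equation}

Let $m$ be a weak limit of the images of $\mu_j$ under $(p,N_1,N_2,\alpha)$. Since $\alpha$ is locally bounded in $L^1$, the projection of $m$ to $H^1\times S^1$ is $\tilde\mu$. We let $\mu_+,\mu_0,\mu_-$ be the projections of its restrictions to $\{\alpha>0\}$, $\{\alpha=0\}$ and $\{\alpha<0\}$.

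Let $\gamma_\delta$ increase smoothly from $0$ to $1$ on $[\delta,2\delta]$, with $\gamma_\delta'\le2/\delta$, and let $0\le\varphi\in C_c^\infty(B_r\times\R^2)$. We apply \eqref{divZ} to $\hat\varphi\gamma_\delta(\alpha)$. By \eqref{layer} and Fatou's lemma,
\[
\int(\Z\varphi+\alpha\varphi)\gamma_\delta(\alpha)\,dm\le C_\varphi\, m\big(\{p\in\overline B_r,\ \delta\le|\alpha|\le2\delta\}\big)^{1/2}.
\]
The right-hand side tends to zero with $\delta$. Hence $-\int\Z\varphi\,d\mu_+\ge\int_{\{\alpha>0\}}\alpha\varphi\,dm$, which proves the claims on $\mu_+$. For $\mu_-$ and $\mu_0$, we use $\gamma_\delta(-\alpha)$ and $1-\gamma_\delta(|\alpha|)$.
\end{proof}

\begin{lemma}\label{transport}
Let $0\le\eta\le1$ be a Borel function with bounded support. Every $\psi\in BV(\R^2)$ with compact support satisfies
\[
\int\eta\,d\mu_E\le\big\|\pi_*(\eta\nu_E\mu_E)-\nabla\psi\big\|,
\]
where $\|\cdot\|$ is the total mass.
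\end{lemma}

\begin{proof}
Let $\Theta_s$ be the contact flow generated by $\phi\circ\delta_{1/R}$, and let $B=B_{8R}$. The bound on the area Jacobian used for \eqref{Qw} also holds when $\e=0$. By minimality and scaling,
\[
P(\Theta_sE;B)\le P(E;B)+Cs^2/R\qquad\text{for }|s|\le R^2 .
\]
Let $\kappa\in C_c^\infty(\R)$ be a probability density, and set
\[
v=\int1_{\Theta_sE}\,\kappa(s)\,ds+\psi(z)\kappa(t).
\]
Let $R$ be large. Then $v=1_E$ near $\partial B$, so that $P(E;B)\le|\nabla_Hv|(B)$ by the coarea formula. Near $\spt\eta$, and for $s\in\spt\kappa$, the map $\Theta_s$ is the vertical translation by $s$. Thus $\nabla_H1_{\Theta_sE}$ is the sum of the translate of $-\eta\nu_E\mu_E$ and of a measure of mass $P(\Theta_sE;B)-\int\eta\,d\mu_E$. We use the triangle inequality and let $R\to\infty$, to obtain
\[
\int\eta\,d\mu_E\le\big\|\kappa*(\eta\nu_E\mu_E)-\nabla_H(\psi\kappa)\big\|,
\]
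where $*$ is the convolution in $t$. The right-hand side differs from the one in the claim by at most $C_{\eta,\psi}\int|\kappa'|$, which can be made arbitrarily small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{entire}]
Let $E$ be a minimizer and let $\Gamma_\pm=\spt(\mu_\pm+\mu_0)$. By Lemma \ref{split}, $(\Phi_{\pm s})_*(\mu_\pm+\mu_0)\le\mu_\pm+\mu_0$ for $s\ge0$. Fix $\ell>0$. To a point $((z,t),n)\in\Gamma_+$ we associate the planar segment $[a,b]=[z,z+\ell Z]$, and to a point of $\Gamma_-$ the segment $[a,b]=[z-\ell Z,z]$. We claim that any $k$ such segments satisfy
\begin{equation}\label{cyclic}
k\ell\le\sum_{i=1}^k|b_{i+1}-a_i|,\qquad b_{k+1}=b_1 .
\end{equation}

Near the $i$-th point, choose a measure $\lambda_i\le(\mu_\pm+\mu_0)/k$, all with the same mass $\theta>0$. We average $(\Phi_{\pm s})_*\lambda_i$ over $0\le s\le\ell$ and sum over $i$. The result has the form $\eta\tilde\mu$ with $0\le\eta\le1$, and its mass is $k\theta$. The planar measure $\sigma=\pi_*(\eta Z\mu_E)$ is $1/\ell$ times the superposition of the oriented segments $[a,b]$ with weights $\lambda_i$.

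Define $\sigma'$ in the same way, but join the initial points of the $i$-th family to the final points of the next one, with weights $\lambda_i\otimes\lambda_{i+1}/\theta$. Then $\sigma-\sigma'$ has compact support and zero divergence, so it is the rotated gradient of a $BV$ function with compact support. Lemma \ref{transport} gives $k\theta\le\|\sigma'\|$. Shrinking the supports of the $\lambda_i$, we get \eqref{cyclic}.

Suppose that $\Gamma_+$ and $\Gamma_-$ are both nonempty. We apply \eqref{cyclic} to one point of each and let $\ell\to\infty$. This gives $|Z_1+Z_2|=2$. Hence $\nu_E$ is constant, and we are in case (i).

Otherwise, passing to the complement if needed, we may assume that $\tilde\mu=\mu_+$. Letting $\ell\to\infty$ in \eqref{cyclic}, we find $\sum\la Z_{i+1},z_i-z_{i+1}\ra\le0$. The pairs $(z,Z)$ coming from $\spt\tilde\mu$ thus form a cyclically monotone set. By \cite[Theorem 24.8]{Ro} and its proof, they satisfy $Z\in\partial\Psi(z)$ for a convex $1$-Lipschitz function $\Psi$ on $\R^2$. We may assume that $\nu_E$ is not constant, so that \eqref{back} holds.

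As in \eqref{divZ}, the nonnegative measure $\Z\tilde\mu$ projects to $-T1_E$. Therefore $E=\{t<u(z)\}$ for some $u:\R^2\to[-\infty,\infty]$. The measure $-T1_E$ is the lift to the graph of $u$ of the Lebesgue measure on $U=\{|u|<\infty\}$. By Lemma \ref{split}, $\mu_E=-W(z)\,T1_E$ for some function $W$. For $\varphi\in C_c(H^1)$, we have
\[
\int\varphi\,d\mu_E=\int\varphi\circ\Phi_\ell\,d\tilde\mu+\int_0^\ell\!\!\int\varphi\circ\Phi_s\,d(\Z\tilde\mu)\,ds .
\]
By \eqref{back}, the first term on the right vanishes for large $\ell$. By monotone convergence, for $\varphi=\varphi(z)\ge0$ we obtain
\begin{equation}\label{WU}
\int_U\varphi\,W\,dz=\int_0^\infty\!\!\int_U\varphi(z+s\nabla\Psi(z))\,dz\,ds .
\end{equation}
As in \eqref{W}, the function $W$ is locally bounded. Hence, in the vertical cylinder over any disk, $|\partial_x1_E|+|\partial_y1_E|\le-C\,T1_E$ for some $C$. On each disk, $u$ is then Lipschitz or identically $\pm\infty$. Since $\partial E\ne\emptyset$, it is finite and locally Lipschitz. Thus $U=\R^2$, $|\nabla\Psi|=1$ a.e., and $W=W_\Psi$ by \eqref{WU}. Computing the normal of the graph, we get \eqref{u}.

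Conversely, let $\Psi$ be as in (ii). Then $\nabla\Psi$ is constant along almost every ray $z+s\nabla\Psi(z)$, and \eqref{W} gives $\div(W_\Psi\nabla\Psi)=1$ in the plane. Hence \eqref{u} has a locally Lipschitz solution, unique up to a constant. For a mollification $\Psi^k$ of $\Psi$, the field $-\Psi^k_yX+\Psi^k_xY$ has zero divergence and length at most one. These fields converge to the normal of the subgraph almost everywhere for its perimeter, so they calibrate it. Half-spaces are calibrated by a constant field.
\end{proof}

\section{Lipschitz regularity of the reduced boundary}\label{S5}

For $b,\eta>0$, consider the cone
\[
\mathcal C(b,\eta)=\big\{(z,t):z\neq0,\ |x|\ge|z|\sin b,\ |t|\le\eta|z|^2\big\}.
\]
Following \cite{FSSC2}, we say that $\partial E$ is an \emph{intrinsic Lipschitz graph} near $p$ if, after a rotation about the $t$-axis, the following holds in a neighborhood of $p$. Every $X$-line passing close to $p$ meets $\partial E$, and there are $b<\pi/2$ and $\eta>0$ such that $q^{-1}q'\notin\mathcal C(b,\eta)$ for all $q,q'\in\partial E$.

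\begin{theorem}\label{main}
Let $E$ be an almost minimizer in $\Omega$, with $\omega(r)\le C_Er^\beta$ for small $r$ and some $0<\beta\le1$. Then, in $\Omega$:
\begin{itemize}
\item[(i)] $\partial E$ is an intrinsic Lipschitz graph near every point of $\partial^*E$;
\item[(ii)] $\nu_E$ is continuous on $\partial^*E$;
\item[(iii)] $\partial E\setminus\partial^*E$ has Hausdorff dimension at most one.
\end{itemize}
In particular, this holds in Darboux charts for isoperimetric sets in any contact sub-Riemannian three-manifold.
\end{theorem}

\begin{remark}\label{sharp}
For the saddle $t=xy/2$, conclusion (i) fails along a horizontal line. Hence (iii) is sharp.

Next, let $\Psi$ be the signed distance from a planar convex body, negative inside, and let the body have a dense set of corners. If $\Psi$ were differentiable on an interior disk, the nearest point projection would map this disk onto a connected set without corners, that is, onto a point. This is impossible, because such a point has a single normal line. For the minimizer given by Theorem \ref{entire}, the set $\partial E\setminus\partial^*E$ is therefore dense in the part of $\partial E$ lying over the body. So (i) cannot be improved to continuity of the normal on a whole neighborhood.
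\end{remark}

We prove (i) by passing a cone condition from one scale to the next, with a summable loss in the angle. The first lemma turns a control of the normal in measure into a cone condition. It is a quantitative form of the main theorem of \cite{MV1}.

\begin{lemma}\label{cone}
Let $E$ be $\eta_0$-minimal in $B_{10\ell}$, and let $0\le a\le\pi/4$ and $0<\eta\le\pi/8$. Suppose that $\partial E$ contains $0$ and a point $(z,t)\in\mathcal C(a+\eta,c\eta)$ with $|z|=\ell$. Then every set $F$ of finite perimeter satisfies
\[
\ell^{-4}|(E\Delta F)\cap B_{10\ell}|+\ell^{-3}\mu_F\big(\{\nu_1<\cos a\}\cap B_{10\ell}\big)\ge c\eta^8 .
\]
\end{lemma}

\begin{proof}
Let $\ell=1$, and name the two points $p,p'$ so that $p^{-1}p'=(v,t')$ with $v_1>0$. Let $v_\pm$ be the rotations of $v$ by $\pm\eta$. Then $\la v_\pm,\nu_F\ra\ge0$ wherever $\nu_1\ge\cos a$. We have
\[
(s_1v_+,0)(s_2v_-,0)(s_3v_+,0)=\Big((s_1+s_3)v_++s_2v_-,\ \tfrac12s_2(s_3-s_1)\sin2\eta\Big).
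\]
For $s_i\in(0,1)$, these products cover a Euclidean ball about $(v,0)$ of radius comparable to $\eta$. If $c$ is small, they cover $B_{c\eta}(p)^{-1}B_{c\eta}(p')$.

The sets $U=B_{c\eta}(p)\setminus E$ and $U'=B_{c\eta}(p')\cap E$ have volume comparable to $\eta^4$, and $\int|U\cap U'g^{-1}|\,dg=|U||U'|$. Hence $|U\cap U'g^{-1}|\ge c\eta^8$ for one of the products $g$ above.

Right translations preserve the volume. Along each of the three steps that form $g$, the points of $U$ that pass from outside $F$ into $F$ have volume at most $\int_{B_{10}}\max\{0,-\la v_\pm,\nu_F\ra\}\,d\mu_F$. Therefore
\[
|U\cap U'g^{-1}|\le2|(E\Delta F)\cap B_{10}|+3\mu_F\big(\{\nu_1<\cos a\}\cap B_{10}\big).\qedhere
\]
\end{proof}

A cone condition controls the normal only up to its sign. The second lemma fixes the sign. We say that $F$ is \emph{$\delta$-flat} if $|(F\Delta\{x<0\})\cap B_1|\le\delta$.

\begin{lemma}\label{orient}
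There are $a_0,\delta_1>0$ such that, if $F$ is $\delta_1$-minimal in $B_2$ and $2\delta_1$-flat, then
\[
\mu_F\big(\{\nu_1<0\}\cap B_{1/4}\big)\le C\mu_F\big(\{|\nu_2|>\sin a_0\}\cap B_1\big).
\]
\end{lemma}

\begin{proof}
Let $e(p,r)=r^{-3}\int_{B_r(p)}(1-\nu_1)\,d\mu_F$. We claim that there is $k\ge2$ with the following property. Suppose that $F$ is $k^{-4}$-minimal in $B_{2k}(p)$, that $p\in\partial F$, and that
\[
e(p,r)\le\frac{c_0}2\ \text{ for }1\le r\le k,\qquad\mu_F\big(\{|\nu_2|>\sin(1/k)\}\cap B_k(p)\big)\le\frac1k .
\]
Then $e(p,r)\le c_0/2$ also for $1/2\le r\le1$.

If not, Lemma \ref{compact} gives a model with $0$ in its boundary and $\nu_2=0$, which is different from $\{x<0\}$ and satisfies $e(0,r)\le c_0/2$ for $r\ge1$. By Lemma \ref{density}, it is not $\{x>0\}$. In Theorem \ref{entire}, $\nabla\Psi$ then takes two opposite values. So the model is bounded by the image of the saddle under an automorphism and a left translation. It is invariant under a half-turn about the vertical line through a boundary point $q$, and this half-turn reverses $\nu$. Thus $e(q,r)=r^{-3}\mu(B_r(q))\ge c_0$. Letting $r\to\infty$, we reach a contradiction.

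Let $a_0=1/k$. If $\delta_1$ is small, then $e(p,r)\le c_0/2$ for $p\in B_{1/4}$ and $1/(4k)\le r\le1/4$, by Lemma \ref{compact}. If $p\in\partial^*F\cap B_{1/4}$ and $\nu_1(p)<0$, then $e(p,r)>c_0/2$ for small $r$. Let $r_p>0$ be the least number such that $e(p,\cdot)\le c_0/2$ on $[r_p,1/4]$. The claim, at the scale $r_p$, gives
\[
\mu_F\big(\{|\nu_2|>\sin a_0\}\cap B_{kr_p}(p)\big)>r_p^3/k .
\]
We conclude by the Vitali covering lemma and the upper density bound.
\end{proof}

We also take $\delta_1$ so small that a $\delta_1$-flat vertical half-space through $0$ has $\nu_1>0$. The next proposition is the step of the iteration. For a constant $\vartheta\in(0,1/100)$ fixed in its proof, we say that $E$ satisfies $\mathrm C(b,\eta)$ at $(p,r)$ if
\[
\partial E_{p,r}\cap\mathcal C(b,\eta)\cap\{\vartheta\le|z|\le2\}=\emptyset .
\]

\begin{proposition}\label{step}
There are $\vartheta,b_1,R_1>0$ such that the following holds for $0<b\le b_1$ and $R\ge R_1$. Let $E$ be $\eta_0$-minimal in $B_{2R}$ and $\delta_1$-flat, with $0\in\partial E$ and $D(E;B_R)\le R^{-23}$. Suppose that $\mathrm C(b,R^{-1/5})$ holds at $(q,1)$ for all $q\in\partial E\cap B_2$. Then $E_{0,\vartheta}$ is $\delta_1$-flat, and $\mathrm C(b+2\eta,c\eta)$ holds at $(0,\vartheta)$ whenever $CR^{-1/8}\le\eta\le\pi/8$.
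\end{proposition}

\begin{proof}
We first replace $E$ by a set to which Theorem \ref{short} applies. Let $g_0=2\cdot1_E-1$ and $g(p)=\int g_0(pq)\kappa(q)\,dq$, where $\kappa$ is a standard mollifier at the scale $R^{-4}$. Then
\[
\|g-g_0\|_{L^1(B_{R/2})}\le CR^{-4}\mu_E(B_R)\le C/R .
\]
Let $h=R^{-22}g$, and let $A$ realize $D(E;B_R)$. Let $F$ minimize $P_A(F;B_R)-\int_{F\cap B_{R/2}}h$ among the sets with $E\Delta F\subset B_{R/2}$. Then $\int(1_E-1_F)h\le R^{-23}$, and so
\begin{equation}\label{close}
|E\Delta F|=\int(1_E-1_F)g_0\le C/R .
\end{equation}
The set $F$ is $CR^{-21}$-minimal in $B_{R/2}$. By Lemma \ref{density}, each point of $\partial F\cap B_3$ lies within distance $CR^{-1/4}$ of $\partial E$.

We apply the automorphism that transforms $P_A$ into $P$, and we dilate by a factor comparable to $1/R$. The new prescribed curvature has $C^2$ norm at most $CR\cdot R^{-22}\cdot(R^5)^4\le1$. By Theorem \ref{short}, scaled back, all points $p\in\partial^*F\cap B_1$ outside a set of measure $C/R$ have the following property. The characteristic arc from $p$ contains a point $p'\in\partial F$ with
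\[
p^{-1}p'=\pm(\nu_2(p),-\nu_1(p),0)+O(R^{-22}).
\]
Moving $p$ and $p'$ to the nearest points of $\partial E$ changes this by $O(R^{-1/4})$. The cone condition then gives $|\nu_2(p)|\le\sin a$, where $a=b+R^{-1/5}$. Since $a\le a_0$ for suitable $b_1$ and $R_1$, Lemma \ref{orient} yields
\begin{equation}\label{normal}
\mu_F\big(\{\nu_1<\cos a\}\cap B_{1/4}\big)\le C/R .
\end{equation}

For any fixed $\vartheta$, the cone condition at $(0,\vartheta)$ follows from \eqref{close}, \eqref{normal} and Lemma \ref{cone}. Finally, suppose that the flatness of $E_{0,\vartheta}$ fails along a sequence with $\vartheta\to0$, $b\to0$ and $R\ge\vartheta^{-5}$. By \eqref{close} and \eqref{normal}, a subsequence of $E_{0,\vartheta}$ and of $F_{0,\vartheta}$ has a common limit with constant normal $(1,0)$. Its boundary contains $0$, by Lemma \ref{density}. This limit is $\{x<0\}$, a contradiction. In this way we fix $\vartheta$, $b_1$ and $R_1$.
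\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We call $p_0\in\partial E$ a flat point if one of its blow-ups is a vertical half-space. The points of $\partial^*E$ are flat, by Lemma \ref{compact}. Let $p_0$ be flat, and rotate so that this blow-up is $\{x<0\}$. Fix $0<b\le\min\{b_1,\pi/8\}$, and set
\[
r_k=\vartheta^kr_0,\qquad R_k=r_k^{-\beta/30},\qquad U_k=B_{r_0+4r_k}(p_0).
\]
If $r_0$ is small, then for $p\in\partial E\cap U_0$ we have
\[
D(E_{p,r_k};B_{R_k})\le C_E(R_kr_k)^\beta R_k^3\le R_k^{-23},
\]
and $\sum_kR_k^{-1/8}$ is as small as we wish. We choose $r_0$ along the sequence that gives the half-space. By Hausdorff convergence, $E_{p,r_0}$ is then $\delta_1$-flat and $\mathrm C(b/2,1)$ holds at $(p,r_0)$, for all $p\in\partial E\cap U_0$.

We apply Proposition \ref{step} repeatedly, with $\eta=CR_k^{-1/8}$. For all $k$ and all $p\in\partial E\cap U_k$, we find that $E_{p,r_k}$ is $\delta_1$-flat and that $\mathrm C(b^k,R_k^{-1/5})$ holds at $(p,r_k)$, where
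\[
b^k=\frac b2+C\sum_{i<k}R_i^{-1/8}\le b .
\]
At each step we may also take $\eta=b$. It follows that $p^{-1}p'\notin\mathcal C(3b,cb)$ for all $p,p'\in\partial E\cap B_{\vartheta r_0}(p_0)$. An $X$-segment of length $\vartheta r_0$ centered near $p_0$ has its endpoints on opposite sides of $\partial E$, again by Hausdorff convergence. This proves (i).

At a point of $\partial^*E$ near $p_0$, the blow-up avoids $\mathcal C(3b,cb)$ in its interior and is $\delta_1$-flat. Hence $\nu_1\ge\cos3b$ there. Since $b$ is arbitrary, we get (ii), and we see that every flat point belongs to $\partial^*E$.

To prove (iii), let
\[
\Exc(p,r)=\min_{|n|=1}r^{-3}\int_{B_r(p)}(1-\la\nu_E,n\ra)\,d\mu_E .
\]
If $\liminf_{r\to0}\Exc(p,r)=0$, then $p$ is flat. So it suffices to consider the set $\mathcal S$ of the boundary points in a given compact set that satisfy $\Exc(p,r)\ge\delta$ for all $r\le\delta$.

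First, consider a model and $\theta$-separated boundary points $q_1,\dots,q_m\in\overline B_1$, with $0<\theta<1$ and $\Exc(q_i,r)\ge\delta$ for all $r$. We claim that $m\le C_\delta/\theta$. By Theorem \ref{entire}, the boundary is a $t$-graph. Its normal is a Lipschitz function of the gradient of a convex Lipschitz function $\Psi$, with constants depending on $\Lambda$. At $z_i=\pi(q_i)$, the set $\partial\Psi(z_i)$ has diameter at least $c\delta$. For the disk $\mathbb D_\theta(z_i)$, convexity then gives
\[
\Delta\Psi(\mathbb D_\theta(z_i))\ge c\delta\theta,\qquad\text{while}\quad\Delta\Psi(\mathbb D_2(0))\le C .
\]
By compactness of models and Theorem \ref{entire}, the measure $|T1_E|$ of the model gives mass at least $c_\delta\theta^2$ to $B_{\theta/2}(q_i)$. These masses are the areas of pairwise disjoint subsets of the disks $\mathbb D_\theta(z_i)$. Hence the disks have overlap at most $C_\delta$, and the claim follows.

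By the claim and Lemma \ref{compact}, for $p\in\mathcal S$ and all small $r$, the set $\mathcal S\cap B_r(p)$ is covered by $C_\delta/\theta$ balls of radius $\theta r$ with centers in $\mathcal S$. Iterating, we obtain $\dim\mathcal S\le\log(C_\delta/\theta)/\log(1/\theta)$. We let $\theta\to0$. The last statement of the theorem follows from Proposition \ref{iso}.
\end{proof}

\section{Isoperimetric boundaries are topological surfaces}\label{S6}

The result of this section needs no rate on $\omega$, and it has no exceptional set.

\begin{theorem}\label{surface}
If $E$ is an almost minimizer in $\Omega$, then $\partial E\cap\Omega$ is a locally flat topological surface. In particular, the closure of an isoperimetric set in a contact sub-Riemannian three-manifold is a topological three-manifold with boundary.
\end{theorem}

We use a regularized distance of the kind introduced in \cite{DFM}. With the homogeneous norm $\|(z,t)\|=(|z|^4+t^2)^{1/4}$, we set for $p\in E\cap\Omega$
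\[
\rho(p)=\Big(\int_{H^1\setminus E}\|q^{-1}p\|^{-5}dq\Big)^{-1},\qquad d(p)=\operatorname{dist}(p,\partial E).
\]
The function $\rho$ is smooth.

\begin{lemma}\label{nocritical}
Given $r_0>0$, there is $s_0>0$, depending only on $\Lambda,\omega,r_0$, such that the following holds. If $p\in E$, $B_{r_0}(p)\Subset\Omega$ and $d(p)\le s_0$, then at $p$
\[
cd\le\rho\le Cd,\qquad J:=(X\rho)^2+(Y\rho)^2+\rho^2(T\rho)^2\ge c .
\]
\end{lemma}

\begin{proof}
The first claim follows from Lemma \ref{density}. The quantity $J$ is invariant under dilations and left translations. Suppose that the second claim fails along a sequence of sets and points, with $d\to0$ and $J\to0$. We rescale by $d$ about a nearest boundary point. A subsequence converges to a model, and the functions $\rho$ converge in $C^1$ near the limit point, because the kernel is integrable at infinity. So $J=0$ at a point of a model.

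For a vertical half-space, $\rho$ is a positive multiple of $d$, and $J>0$. For a subgraph, $T(1/\rho)$ is the integral of the kernel against the positive measure $-T1_E$, and again $J>0$. The same holds for a supergraph. By Theorem \ref{entire}, there are no other models.
\end{proof}

Near the boundary, the vector field
\[
V=J^{-1}\big\{(X\rho)X+(Y\rho)Y+\rho^2(T\rho)T\big\}
\]
thus satisfies $V\rho=1$. Its horizontal part is bounded by $C$, and its $T$-component by $C\rho$. Hence an integral curve that reaches the level $\rho=r$ from below has diameter at most $Cr$.

\begin{proof}[Proof of Theorem \ref{surface}]
Let $p\in\partial E\cap\Omega$ and let $B$ be a neighborhood of $p$. We claim that the inclusion $E\cap B_r(p)\to E\cap B$ is null-homotopic for some $r>0$.

Let each point $q\in E\cap B_r(p)$ follow $V$ for the time $\max\{r-\rho(q),0\}$. This deforms $E\cap B_r(p)$, inside $E\cap B_{Cr}(p)$, into the set $E\cap B_{Cr}(p)\cap\{d\ge cr\}$. Take $r=r_j\to0$ such that $E_{p,r_j}$ converges to a model $E_\infty$. After rescaling, these sets lie in a fixed compact subset of $E_\infty$. By Theorem \ref{entire}, $E_\infty$ is homeomorphic to $\R^3$. So that compact set contracts to a point inside a larger compact subset of $E_\infty$, which is contained in $E_{p,r_j}$ for large $j$. This proves the claim. The same holds for the exterior of $E$.

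We use Borel--Moore homology with coefficients in $\mathbb Z_2$. For a small Euclidean ball $B$ about $p$, Alexander duality gives
\[
H_k(B\cap\partial E)\cong\tilde H^{2-k}(B\setminus\partial E).
\]
By the claim, the direct limit as $B$ shrinks to $p$ is zero for $k\ne2$. For $k=2$ it is $\mathbb Z_2$, with generator $1_E$. Thus the local homology sheaf of $\partial E\cap\Omega$ is constant and concentrated in degree two, and $\partial E\cap\Omega$ is a homology $2$-manifold.

Every second countable homology $2$-manifold is a topological surface. This theorem goes back to Wilder, see \cite[Theorem V.16.32]{Br}. By a theorem of Bing \cite{Bi}, a surface in a three-manifold is locally flat if its complement is locally simply connected at each point of the surface. This hypothesis also follows from the claim. The statement on isoperimetric sets follows from Proposition \ref{iso}.
\end{proof}

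In the last result, $M$ carries its contact volume. This is the volume for which $X_1,X_2,[X_1,X_2]$ has unit volume whenever $X_1,X_2$ is an orthonormal horizontal frame. We use the theorem of \cite{CKL}: the minimizers of $P(E;H^1)|E|^{-3/4}$ are exactly the left translates and dilates of Pansu's ball.

\begin{theorem}\label{small}
Let $M$ be a closed contact sub-Riemannian three-manifold. There is $v_0>0$ such that every set minimizing $P_M$ among the sets of a given volume $v\in(0,v_0)$ has closure homeomorphic to a closed ball.
\end{theorem}

\begin{proof}
Let $E_j$ be minimizers of volume $r_j^4\to0$, and let $I$ be the isoperimetric constant of $H^1$. Every point of $M$ has a Darboux chart in which the metric and the volume are the standard ones at the origin. Small Pansu balls in such a chart give $P_M(E_j)\le(I+o(1))r_j^3$. A partition of unity gives $(I-o(1))\|f\|_{4/3}\le|\nabla_Hf|(M)$ for functions $f$ that vanish outside $E_j$.

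Cover $M$, with bounded overlap, by balls of radius $Cr_j$. By the relative isoperimetric inequality, one of them contains a fixed fraction of the volume of $E_j$. We rescale by $r_j$ in a chart as above, centered at this ball. A subsequence converges in $L^1_{\rm loc}$ to a set $E$ of volume $\theta\in(0,1]$. We apply the Sobolev inequality to $\zeta1_{E_j}$ and $(1-\zeta)1_{E_j}$, where $\zeta$ is a cutoff at a large rescaled radius. This gives $\theta^{3/4}+(1-\theta)^{3/4}\le1$. Hence $\theta=1$, and $E$ is a Pansu ball.

Near each of two distinct points of $\partial E$, there is a compactly supported contact field whose flow changes $|E|$ to first order. For large $j$, these flows correct the volume of the rescaled sets at a cost that is linear, uniformly in $j$. As in Proposition \ref{iso}, the rescaled sets then satisfy \eqref{almost} with $\omega(r)=Cr$ for small $r$, uniformly in $j$ and around every point of $M$. Since $\theta=1$, Lemma \ref{density} shows that they are contained in a fixed ball of the chart, and that their boundaries converge to $\partial E$.

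Let $\rho_j,\rho$ be the regularized distances of the rescaled sets and of $E$. By Lemma \ref{nocritical}, there is $s>0$ such that none of these functions has a critical value in $(0,2s]$. Using the flow of $V$, we see that $E_j$ is diffeomorphic to $\{\rho_j>s\}$, and $E$ to $\{\rho>s\}$. Since $\rho_j\to\rho$ smoothly on compact subsets of $E$, these superlevel sets are diffeomorphic for large $j$. Thus $E_j$ is diffeomorphic to $\R^3$.

By Theorem \ref{surface}, $\overline E_j$ is a compact contractible three-manifold, contained in a chart and with locally flat boundary. Its boundary is therefore a sphere, and $\overline E_j$ is a ball by the Schoenflies theorem.
\end{proof}

\end{document}
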